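\documentclass[a4paper, 11pt]{article}
\usepackage{a4wide, amsmath, amssymb, amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\covol}{covol}

\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{question}[lemma]{Question}
\newtheorem{comments}[lemma]{Comments}

\title{\sffamily\bfseries Forms in many variables with the same value set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a definite non-singular form over $\Q$ in $n \geq 3$ variables, of degree $d > (2-1/n)^{2n-2}$. We determine the non-singular forms $G$ of degree $d$ with $G(\Z^n) = F(\Z^n)$, and we count the values of $F$ asymptotically. The proof rests on an optimal Bombieri--Pila theorem in every dimension. In the same range we show that a smooth hypersurface of degree $d$ in $\PP^{2n-1}$ has $O(B^{n-\delta})$ rational points of height at most $B$ outside finitely many linear spaces. In particular, almost all equal sums of $n$ positive $d$-th powers are trivial. For $n=3$ the range is $d \geq 8$.
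\end{abstract}

\section{Introduction}
Let ${\rm Form}(n,d)$ be the set of forms of degree $d$ in $n$ variables, with rational coefficients, whose gradient has no zero in $\C^n \setminus \{0\}$. Our subject is

\begin{question}
\label{question}
Given $F \in {\rm Form}(n,d)$, which $G \in {\rm Form}(n,d)$ satisfy $G(\Z^n) = F(\Z^n)$? Are there any besides the forms $F \circ \rho$ with $\rho \in {\rm GL}(n,\Z)$?
\end{question}

Fouvry and Koymans \cite{FK1, FK2, FK3} settled the case $n=2$, $d \geq 3$ in terms of the group
$$
{\rm Aut}(F,\Q) := \{\gamma \in {\rm GL}(n,\Q) : F \circ \gamma = F\}.
$$
The forms $G$ fill at most two ${\rm GL}(2,\Z)$--classes, and a second class requires an automorphism of order $3$. The same group governs the asymptotic formula of Stewart and Xiao \cite{SX} for the number of values of a binary form.

We treat any number of variables, under the condition
\begin{equation}
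\label{range}
n \geq 3 \quad \text{and} \quad d > \Bigl(2 - \frac1n\Bigr)^{2n-2}.
\end{equation}
For $n = 3, 4, 5$ this means $d \geq 8$, $d \geq 29$, $d \geq 111$, and $d \geq 4^{n-1}$ always suffices. A form is {\it definite} if it has no zero in $\R^n \setminus \{0\}$. Its degree is then even. For such forms the answer to Question \ref{question} is as follows.

\begin{theorem}
\label{central}
Assume \eqref{range}. Let $F \in {\rm Form}(n,d)$ be definite. Then $\Gamma := {\rm Aut}(F,\Q)$ is finite and the following statements hold.
\begin{enumerate}
\item A form $G \in {\rm Form}(n,d)$ satisfies $G(\Z^n) = F(\Z^n)$ if and only if $G = F \circ \rho$ for some $\rho \in {\rm GL}(n,\Q)$ with
\begin{equation}
\label{covering}
\bigcup_{\gamma \in \Gamma} \gamma \rho \Z^n = \bigcup_{\gamma \in \Gamma} \gamma \Z^n.
\end{equation}
\item The number of ${\rm GL}(n,\Z)$--classes of such $G$ is bounded in terms of $n$ alone. It equals $1$ if $|\Gamma| \leq 4$.
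\item There is $\delta = \delta(n,d) > 0$ such that, for $T \geq 1$,
$$
|F(\Z^n) \cap [-T,T]| = w_F A_F\, T^{n/d} + O_F\bigl(T^{(n-\delta)/d}\bigr).
$$
Here $A_F$ is the volume of $\{x \in \R^n : |F(x)| \leq 1\}$ and
$$
w_F := \frac{1}{|\Gamma|} \sum_{\emptyset \neq S \subseteq \Gamma} \frac{(-1)^{|S|-1}}{\covol\bigl(\bigcap_{\gamma \in S} \gamma \Z^n\bigr)} > 0.
$$
\end{enumerate}
\end{theorem}

By \cite{FK2}, the form $x^4+y^4$ is determined by its value set. Sums of three powers behave differently.

\begin{corollary}
\label{three}
Let $d \geq 8$ be even. The value set of $G \in {\rm Form}(3,d)$ is the set of sums of three $d$-th powers of integers if and only if $G$ is ${\rm GL}(3,\Z)$--equivalent to one of the three inequivalent forms
$$
x^d + y^d + (y + kz)^d, \qquad k \in \{1,2,3\}.
$$
\end{corollary}

The difficulty in Theorem \ref{central} is to show that almost all solutions of $F(x) = G(y)$ come from linear maps. We prove such a statement for every smooth hypersurface, definite or not.

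\begin{theorem}
\label{hyper}
Assume \eqref{range}. There is $\delta = \delta(n,d) \in (0,1)$ with the following property. A smooth hypersurface $X \subset \PP^{2n-1}(\C)$ of degree $d$ contains $O_{n,d}(1)$ linear spaces of dimension $n-1$, and only $O_{n,d}(B^{n-\delta})$ rational points of $X$ of height at most $B$ lie outside them.
\end{theorem}

\begin{corollary}
\label{paucity}
Assume \eqref{range}. The equation
$$
x_1^d + \dots + x_n^d = y_1^d + \dots + y_n^d
$$
has $n!\,B^n + O_{n,d}(B^{n-\delta})$ solutions in integers $1 \leq x_i, y_i \leq B$.
\end{corollary}

The closest earlier work is due to Salberger and Wooley \cite{SW}. They prove estimates of the type of Theorem \ref{hyper} when the degree is superexponential in the dimension, and they obtain Corollary \ref{paucity} for $d \geq (2n)^{4n}$. See \cite{LRT} for a recent development of their approach. For $n=3$, Corollary \ref{paucity} was proved by Browning and Heath-Brown \cite{BHB3} for $d \geq 33$ and by Salberger \cite{Sa05} for $d > 25$.

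The method of \cite{SW} cuts the dimension down one step at a time, and it pays for a new set of congruence conditions at every step. Our main new idea is a way to pay only once. Its simplest expression is the next theorem.

\begin{theorem}
\label{BP}
Let $X \subseteq \C^N$ be a variety of dimension $r$ and degree $D$, let $t \geq 1$ and let $\eps > 0$. Then
$$
O_{N,D,t,\eps}\bigl(B^{r/t+\eps}\bigr)
$$
points of $X \cap \Z^N \cap [-B,B]^N$ lie on no subvariety $V \subseteq X$ with $\deg V < t^{\dim V}$. For all positive integers $r$ and $t$, the exponent $r/t$ is best possible.
\end{theorem}

For $r=1$ this is the theorem of Bombieri and Pila \cite{BoP, Pila}, and for $r=2$ it follows from Salberger's global determinant method \cite{Sa23}. Verzobio \cite{Ver} has a weaker bound for smooth threefolds in $\C^4$. In general, cutting step by step gives the exponent $r(r+1)/(2t)$. A projective consequence of our method, also due to Salberger \cite{Sa23} when $r=2$, is

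\begin{theorem}
\label{gentype}
Let $X \subset \PP^{r+1}(\C)$ be a smooth hypersurface of degree $d \geq r+3$. Outside a proper closed subset of $X$, independent of $B$ and of degree $O_{r,d}(1)$, the number of rational points of height at most $B$ on $X$ is $O_{r,d,\eps}(B^{(r+1)/d^{1/r}+\eps})$.
\end{theorem}

We do not settle Question \ref{question} in degrees below \eqref{range}; for definite ternary forms of degree greater than $2$ this leaves $d = 4$ and $d = 6$. Nor do we treat indefinite forms, for which $F(x) = G(y)$ gives us no bound for $y$ in terms of $x$.

\section{From congruence classes to subvarieties}
\subsection{Conventions}
An {\it algebraic set} is a Zariski closed subset of $\PP^N(\C)$ or of $\C^N$, and a {\it variety} is an irreducible algebraic set. The degree of an algebraic set is the sum of the degrees of all its irreducible components. We use three standard facts.

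\begin{itemize}
\item One has $\deg(Y \cap Y') \leq \deg Y \deg Y'$, and any family of forms of degree at most $k$ defines an algebraic set of degree $O_{N,k}(1)$ (B\'ezout's inequality).
\item A variety $V \subseteq \PP^N$ of degree $e$ is cut out by the forms of degree $e$ vanishing on it. At a non-singular point of $V$, their gradients span a space of dimension $N - \dim V$. This is seen by taking cones over $V$, as in the proof of \cite[Theorem 1]{Mum}. Hence the singular locus of $V$ has degree $O_{N,e}(1)$.
\item An affine algebraic set of dimension $m$ and degree $e$ has $O_{N,e}(R^m)$ integral points in $[-R,R]^N$, for $R \geq 1$. We call this the {\it trivial bound}.
\end{itemize}

A rational point of $\PP^N$ is represented by a primitive integral vector $(x_0, \dots, x_N)$, and its height is $\max |x_i|$. We count rational and integral points at the same time, by means of a parameter $\kappa \in \{0,1\}$.

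\begin{definition}
Let $Y \subseteq \PP^N$ be an algebraic set. If $\kappa = 1$, then $Y(B)$ is the set of rational points of $Y$ of height at most $B$. If $\kappa = 0$, then $Y(B)$ is the set of points $(1 : x_1 : \dots : x_N)$ of $Y$ with $x_i \in \Z \cap [-B,B]$. For a variety $V$ of dimension $m \geq 1$ and degree $e$ we put
$$
\theta(V) := \frac{m+\kappa}{m\, e^{1/m}}.
$$
Two rational points are congruent modulo a squarefree integer $q$ if they have the same image in $\PP^N(\mathbb F_p)$ for every prime $p \mid q$.
\end{definition}

\begin{lemma}
\label{modp}
Let $W \subseteq \PP^N$ be an algebraic set of dimension at most $m$ and degree at most $D$. For every prime $p$, the rational points of $W$ have $O_{N,D}(p^m)$ images in $\PP^N(\mathbb F_p)$.
\end{lemma}

\begin{proof}
The set $W$ is cut out by forms of degree at most $D$. Write each of them as $\sum c_i f_i$, with rational forms $f_i$ and with $c_i \in \C$ linearly independent over $\Q$. All the $f_i$ together cut out a set $W' \subseteq W$ of degree $O(1)$, defined over $\Q$, with the same rational points as $W$. The closure in $\PP^N_\Z$ of a $\Q$--irreducible component of $W'$ is integral and flat over $\Z$. Its fibre at $p$ is therefore equidimensional, with the same dimension and degree as that component. So this fibre has $O(p^m)$ points over $\mathbb F_p$.
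\end{proof}

\subsection{The auxiliary form of one class}
The following lemma is the usual $p$-adic determinant argument of Heath-Brown \cite{HB} and Salberger \cite{Sa07, Sa23}. We include a proof, because it matters that a single integer $\Delta$ serves for all the moduli $q$.

\begin{lemma}
\label{det}
Given $N$, $D$ and $\eta > 0$, there is a constant $C$ with the following property. Let $B \geq C$, let $V \subseteq \PP^N$ be a variety of dimension $m \geq 1$ and degree $e \leq D$, and let $x \in V(B)$ be a non-singular point of $V$. Then there is an integer $1 \leq \Delta \leq B^C$ such that, for every squarefree $q \geq B^{\theta(V)+\eta}$ coprime to $\Delta$, some form of degree at most $C$ vanishes at all points of $V(B)$ congruent to $x$ modulo $q$, but not identically on $V$.
\end{lemma}

\begin{proof}
If a form of degree $e$ vanishes on $V(B)$ but not on $V$, we take this form and $\Delta = 1$. Otherwise the space of forms of degree $e$ vanishing on $V$ is defined by linear equations with integral coefficients of size at most $B^e$. By Cramer's rule it has a basis of forms with integral coefficients of size $B^{O(1)}$. Choose $f_1, \dots, f_{N-m}$ in this basis with independent gradients at $x$. We may assume that $x_0 \neq 0$. By Euler's identity the matrix $(\partial f_i / \partial x_j (x))$, with $1 \leq j \leq N$, has a non-zero minor $J$ of order $N-m$. We put $\Delta := |x_0 J|$, so that $\Delta \leq B^{O(1)}$.

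Let $h(j) = e j^m/m! + O(j^{m-1})$ be the Hilbert function of a hypersurface of degree $e$ in $\PP^{m+1}$. A general linear projection shows that the Hilbert function of $V$ is at least $h$. So there are monomials $M_1, M_2, \dots$ in the last $N$ coordinates, linearly independent on the affine part $x_0 = 1$ of $V$, with $\deg M_i \leq j$ for $i \leq h(j)$. Fix a large integer $k$, put $s := h(k)$, and let $\widetilde M_1, \dots, \widetilde M_s$ be the homogenizations of $M_1, \dots, M_s$ in degree $k$. It suffices to prove that
$$
\mathcal D := \det\bigl(\widetilde M_i(y^{(j)})\bigr)_{1 \leq i,j \leq s}
$$
vanishes whenever $y^{(1)}, \dots, y^{(s)} \in V(B)$ are congruent to $x$ modulo $q$. Indeed, a non-trivial linear combination of the $\widetilde M_i$ then vanishes at all such points.

The entries of the $i$-th row are bounded by $B^k$, and by $B^{\deg M_i}$ if $\kappa = 0$. Since
$$
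\sum_{i \leq s} \deg M_i \leq ks - \sum_{0 \leq j<k} h(j) = \frac{m}{m+1}\,ks + O(s),
$$
we have in both cases
\begin{equation}
\label{upper}
|\mathcal D| \leq s!\, B^{\frac{m+\kappa}{m+1}ks + O(s)}.
\end{equation}

Let $p \mid q$ and let $y$ be one of the $y^{(j)}$. As $p \nmid \Delta$, the integer $y_0$ is a $p$-adic unit and all the differences $y_i/y_0 - x_i/x_0$ lie in $p\Z_p$. Let $z(y)$ be the vector formed by the $m$ differences whose index is not a column of $J$. Hensel's lemma, applied to $f_1, \dots, f_{N-m}$, expresses every $y_i/y_0$ as a power series in $z(y)$ whose coefficients lie in $\Z_p$ and do not depend on $y$. The same then holds for $y_0^{-k}\widetilde M_i(y)$. When we expand $\mathcal D$ by multilinearity in the rows, only the terms involving $s$ distinct monomials in $z$ survive. Hence $q^\nu \mid \mathcal D$, where $\nu$ is the least possible sum of the degrees of $s$ distinct monomials in $m$ variables. We have
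$$
\nu = \frac{m}{m+1}(m!\,s)^{1/m}s + O(s) = \frac{m}{m+1}\,e^{1/m}ks + O(s),
$$
and therefore
$$
q^\nu \geq B^{\frac{m+\kappa}{m+1}ks + \frac{\eta}{2}ks + O(s)}.
$$
This exceeds the bound \eqref{upper} once $k$, and then $B$, is large in terms of $N$, $D$ and $\eta$. So $\mathcal D = 0$.
\end{proof}

\subsection{Covering the points of bounded height}
Everything else in the paper depends on the next proposition.

\begin{prop}
\label{key}
Let $X \subseteq \PP^N$ be an algebraic set of dimension at most $r$ and degree at most $D$. Let $\theta_1 \geq \dots \geq \theta_r > 0$ and $\eps > 0$. Call a variety $V \subseteq X$ of dimension $m \geq 1$ special if $\theta(V) > \theta_m$. Then, for every $B \geq 1$, we have $X(B) = E_0 \cup E_1 \cup \dots \cup E_r$, where
\begin{enumerate}
\item the set $E_0$ has $O(B^{\theta_1 + \dots + \theta_r + \eps})$ elements,
\item for $1 \leq m \leq r$, the set $E_m$ is a union of $O(B^{m\theta_m + \theta_{m+1} + \dots + \theta_r + \eps})$ sets $V \cap \fa$. Here $V$ is special, of dimension $m$ and degree $O(1)$, and $\fa$ is a congruence class of $X(B)$ modulo a squarefree integer $q \geq B^{\theta_m}$.
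\end{enumerate}
The implied constants depend only on $N$, $D$, $\theta_1, \dots, \theta_r$ and $\eps$.
\end{prop}

\begin{comments}
\begin{enumerate}
\item Lemma \ref{det} confines a class modulo $q$ to a subvariety $V$. One would like to apply it again to $V$ with the same $q$. The obstacle is that $V$ depends on $q$, so that $q$ need not be coprime to the new $\Delta$.
\item We run the construction for many moduli at once. For a given point, either it drops to a smaller dimension, or the variety through it is the same for a large family of moduli. In the second case one of these moduli is coprime to $\Delta$.
\item The idea of comparing the components attached to moduli that differ by a prime is Salberger's \cite[Lemma 3.2]{Sa23}. He follows a chain of divisors down to the modulus $1$, which brings in hypersurfaces whose degree is a power of $B$. We exchange primes instead of removing them, and we organize the exchanges by Ramsey's theorem. All degrees then remain bounded, so the argument can be repeated in every dimension.
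\end{enumerate}
\end{comments}

\begin{proof}[Proof of Proposition \ref{key}]
We may assume that $B$ is large. Put $\eta := \eps/(r(r+1))$ and
$$
j_{r+1} := 0, \qquad j_m := \lceil \theta_m/\eta \rceil + r - m + 1 \quad (1 \leq m \leq r).
$$
Then $j_1 > \dots > j_r > j_{r+1}$, and for $m \leq r$ we have
\begin{equation}
\label{jm}
\theta_m + \eta \leq \eta j_m \leq \theta_m + (r+1)\eta.
\end{equation}
Let $\mathcal P$ be a set of $K$ primes in $[B^\eta, 2B^\eta]$, where the constant $K$ will be fixed below. For $A \subseteq \mathcal P$, let $q_A$ be the product of the primes in $A$. An {\it $A$--class} is a congruence class of $X(B)$ modulo $q_A$, and $[x]_A$ is the $A$--class of $x$.

\vskip .3cm \noindent $\bullet$ {\it Construction of auxiliary sets.}
For $m = r, r-1, \dots, 0$, for each $A \subseteq \mathcal P$ with $|A| = j_{m+1}$ and for each $A$--class $\fa$, we define an algebraic set $W_m(A,\fa) \subseteq X$. It will have dimension at most $m$ and degree at most a constant $D_m$ {\it that does not depend on $K$}. We start with $W_r(\emptyset, X(B)) := X$ and $D_r := D$.

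Suppose that the sets $W_m$ are defined, with $m \geq 1$. Let $C_m$ be the constant of Lemma \ref{det} for $N$, $D_m$ and $\eta$. Let $|A'| = j_m$ and let $\fa'$ be an $A'$--class. Consider the sets $W_m(A,\fa)$, where $A$ runs over the subsets of $A'$ with $j_{m+1}$ elements and $\fa$ is the $A$--class containing $\fa'$. Let $\mathcal U(A',\fa')$ be the collection of all irreducible components of these sets that meet $\fa'$. We define $W_{m-1}(A',\fa')$ as the union of
\begin{itemize}
\item[(a)] the members of $\mathcal U(A',\fa')$ of dimension less than $m$,
\item[(b)] the singular loci of the members, and the intersections of two distinct members,
\item[(c)] for each member $V$ such that some form of degree at most $C_m$ vanishes on $V \cap \fa'$ but not on $V$, the zero set in $V$ of one such form.
\end{itemize}
This set has dimension at most $m-1$. The degrees of the members add up to at most $2^{j_m}D_m$, so its degree is at most a constant $D_{m-1}$ depending only on $N$, $j_m$, $D_m$ and $C_m$.

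Let $E_0$ be the set of points of $X(B)$ lying in one of the finite sets $W_0(A,\fa)$. For $m \geq 1$, let $E_m$ be the union of the sets $V \cap \fa'$, where $|A'| = j_m$, where $\fa'$ is an $A'$--class, and where $V \in \mathcal U(A',\fa')$ is special of dimension $m$. By \eqref{jm} we have $q_{A'} \geq B^{\theta_m+\eta}$.

\vskip .3cm \noindent $\bullet$ {\it Choice of $K$.}
Put $K_0 := j_1$. For $m = 1, \dots, r$, Ramsey's theorem provides an integer $K_m$ with the following property. If the $j_m$--element subsets of a set of size $K_m$ are coloured red and blue, then there is a subset of size $K_{m-1}$ within which all of them are red, or a subset of size $j_m + \lceil C_m/\eta \rceil$ within which all of them are blue. We take $K := K_r$. This is not circular, since the $C_m$ do not depend on $K$.

\vskip .3cm \noindent $\bullet$ {\it The sets $E_m$ have the stated size.}
Let $n_m$ be the number of pairs $(A',\fa')$ with $|A'| = j_m$ and $\mathcal U(A',\fa') \neq \emptyset$, and put $n_{r+1} := 1$. For such a pair, $\fa'$ meets some $W_m(A,\fa)$ with $A \subseteq A'$ and $\fa' \subseteq \fa$. At most $n_{m+1}$ pairs $(A,\fa)$ have $W_m(A,\fa) \neq \emptyset$, and there are $O(1)$ choices for $A'$. Once these are fixed, $\fa'$ is determined by the images of a rational point of $W_m(A,\fa)$ modulo the primes of $A' \setminus A$. Lemma \ref{modp} gives
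$$
n_m \ll n_{m+1} B^{\eta m (j_m - j_{m+1})}.
$$
By induction and \eqref{jm},
$$
n_m \ll B^{\eta(mj_m + j_{m+1} + \dots + j_r)} \leq B^{m\theta_m + \theta_{m+1} + \dots + \theta_r + \eps}.
$$
This is what we need, because $|E_0| \ll n_1$ and $E_m$ is made of $O(n_m)$ sets $V \cap \fa'$.

\vskip .3cm \noindent $\bullet$ {\it The sets $E_m$ cover $X(B)$.}
Let $x \in X(B)$ lie outside $E_1 \cup \dots \cup E_r$. We show by descending induction on $m$ that there is a set $\mathcal Q_m \subseteq \mathcal P$ of size $K_m$ such that
\begin{equation}
\label{induction}
x \in W_m(A,[x]_A) \quad \text{for all } A \subseteq \mathcal Q_m \text{ with } |A| = j_{m+1}.
\end{equation}
For $m = r$ we take $\mathcal Q_r = \mathcal P$. For $m = 0$, the choice $A = \mathcal Q_0$ will give $x \in E_0$.

Assume \eqref{induction} for some $m \geq 1$. Colour a $j_m$--element set $A' \subseteq \mathcal Q_m$ red if $x \in W_{m-1}(A',[x]_{A'})$, and blue otherwise. A red subset of size $K_{m-1}$ can serve as $\mathcal Q_{m-1}$. So it remains to rule out a blue subset $\mathcal B \subseteq \mathcal Q_m$ of size $j_m + \lceil C_m/\eta \rceil$.

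Let $A' \subseteq \mathcal B$ have $j_m$ elements. By \eqref{induction}, the point $x$ lies on a member of $\mathcal U(A',[x]_{A'})$. Since $A'$ is blue, (a) and (b) show that this member is unique, that it has dimension $m$, and that it is non-singular at $x$. We call it $V(A')$.

If $A''$ is obtained from $A'$ by exchanging one prime within $\mathcal B$, then $A' \cap A''$ contains a set $A$ with $j_{m+1}$ elements. By \eqref{induction}, some component of $W_m(A,[x]_A)$ passes through $x$. By uniqueness it equals both $V(A')$ and $V(A'')$. Any two $j_m$--element subsets of $\mathcal B$ are linked by a sequence of exchanges. Hence $V := V(A')$ does not depend on $A'$.

As $x \notin E_m$, the variety $V$ is not special, so $\theta(V) \leq \theta_m$. Let $\Delta \leq B^{C_m}$ be attached to $V$ and $x$ by Lemma \ref{det}. At most $C_m/\eta$ primes of $\mathcal B$ divide $\Delta$. We can therefore choose $A' \subseteq \mathcal B$, with $j_m$ elements, such that $q_{A'}$ is coprime to $\Delta$. Since $q_{A'} \geq B^{\theta(V)+\eta}$, Lemma \ref{det} shows that (c) applies to $V$ and $[x]_{A'}$. The form chosen in (c) vanishes at $x$. So $A'$ is red, a contradiction.
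\end{proof}

\subsection{Proof of Theorem \ref{BP}}
Apply Proposition \ref{key} to the projective closure of $X$, with $\kappa = 0$ and all $\theta_m$ equal to $1/t$. A variety $V$ is special exactly when $\deg V < t^{\dim V}$. So the points to be counted lie in $E_0$.

For the optimality, let $X \subset \C^{2r}$ be given by $y_i = x_i^t$ for $1 \leq i \leq r$. It has $\gg B^{r/t}$ integral points in $[-B,B]^{2r}$. On a subvariety $V$ of dimension $m$, some $m$ of the $x_i$ are algebraically independent. Every monomial in them of degree at most $t(k - mt)$ agrees on $X$ with a polynomial of degree at most $k$. Hence the Hilbert function of $V$ is at least $(1+o(1))(tk)^m/m!$ as $k \to \infty$, and $\deg V \geq t^m$. So no point of $X$ is excluded from the count. \qed

\section{About subvarieties of small degree}
\subsection{The loci that they sweep out}
In this section $X \subset \PP^{r+1}$ is a smooth hypersurface, defined by a form $\Phi$ of degree $d$.

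\begin{definition}
For $m \geq 1$ put $\ell_m := \max(0, r+1-2m)$. A variety $V \subseteq X$ of dimension $m$ is small if $\deg V < d - \ell_m$. We write $\Sigma_m$ for the union of the small varieties of dimension $m$.
\end{definition}

\begin{prop}
\label{sweep}
The set $\Sigma_m$ is algebraic, of degree $O_{r,d}(1)$. It has dimension at most $r-m$ if $2m \leq r$, and it is empty if $2m > r$.
\end{prop}

Several cases are known. For $r=2$ this is the theorem of Colliot-Th\'el\`ene in the appendix to \cite{HB}. For $2m = r$ it extends Starr's finiteness theorem for linear spaces in the appendix to \cite{BHB}. For $2m > r$ it follows from the Lefschetz theorem, and for $m=1$ one may compare \cite[Lemma 6.1]{Sa05}.

\begin{proof}
Write $\ell = \ell_m$. The non-zero effective $m$--cycles $Z$ in $\PP^{r+1}$ of degree less than $d - \ell$ are parametrized by finitely many projective Chow varieties. The conditions that $x$ lies in the support of $Z$, and that $\Phi$ vanishes on this support, are closed in $(\Phi, Z, x)$. Eliminating $Z$, we obtain a closed set of pairs $(\Phi,x)$ which depends only on $r$, $d$ and $m$, and whose fibre over $\Phi$ is $\Sigma_m$. This proves the first assertion.

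The other two assertions say that $\dim \Sigma_m < m + \ell$. Suppose that this fails. Then some irreducible family of small varieties, of dimension $m$ and of a fixed degree $e$, sweeps out a set of dimension at least $m+\ell$. We resolve the singularities of its total space and shrink its base. This gives a smooth projective morphism $\mathcal Y \to T$ of smooth quasi-projective varieties, and a morphism $f : \mathcal Y \to X$ of generic rank at least $m+\ell$ which maps each fibre birationally onto a member of the family.

Let $y$ be a general point of $\mathcal Y$, let $Y$ be the fibre through $y$, and put $V := f(Y)$. Choose local analytic coordinates $t_1, t_2, \dots$ on $T$, centred below $y$, such that $f$ is an immersion at $y$ on the submanifold $\mathcal Y'$ defined by $t_i = 0$ for $i > \ell$.

\vskip .3cm \noindent $\bullet$ {\it Tangent spaces described by forms of low degree.}
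Near any point of $Y$, take coordinates $u_1, \dots, u_m, t_1, \dots, t_\ell$ on $\mathcal Y'$ and a holomorphic lift $\mathbf f$ of $f$ to $\C^{r+2} \setminus \{0\}$. Put
$$
\omega := \mathbf f \wedge \frac{\partial \mathbf f}{\partial u_1} \wedge \dots \wedge \frac{\partial \mathbf f}{\partial u_m} \wedge \frac{\partial \mathbf f}{\partial t_1} \wedge \dots \wedge \frac{\partial \mathbf f}{\partial t_\ell}.
$$
Replacing $\mathbf f$ by $\lambda \mathbf f$ multiplies $\omega$ by $\lambda^{m+\ell+1}$, and changing the $u_i$ multiplies it by a Jacobian. So the coordinates of $\omega \, du_1 \wedge \dots \wedge du_m$ are global sections of $K_Y \otimes f^*\mathcal O(m+\ell+1)$ on $Y$, where $K_Y$ is the canonical bundle. They do not all vanish at $y$. Since $\Phi(\mathbf f) = 0$, the linear form $\nabla\Phi(\mathbf f)$ kills every factor of $\omega$.

A general linear projection maps $V$ birationally onto a hypersurface $V' \subset \PP^{m+1}$ of degree $e$, and $Y \to V'$ is a resolution of singularities. By adjunction, the direct image of $K_Y$ is a subsheaf of $\mathcal O_{V'}(e-m-2)$, see \cite[Proposition 9.3.48]{Laz}. Moreover, every global section of $\mathcal O_{V'}(k)$ is the restriction of a form of degree $k$. We obtain a multivector $\tau(x)$ whose coordinates are forms of degree
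$$
(e-m-2) + (m+\ell+1) = e + \ell - 1,
$$
and which is a non-zero multiple of $\omega \neq 0$ over a dense open set $U \subseteq V$. Thus, for $x \in U$, the multivector $\tau(x)$ represents a subspace $P_x$ of dimension $m+\ell+1$ of the hyperplane $\ker \nabla\Phi(x) \subset \C^{r+2}$.

\vskip .3cm \noindent $\bullet$ {\it Comparison with the gradient.}
Fix $x^* \in U$ and put $c := r-m-\ell$. Choose vectors $v_1, \dots, v_c$ which, together with $P_{x^*}$, span $\ker \nabla\Phi(x^*)$. The definition of $\ell$ gives $c \leq m-1$. Hence the $c$ equations $\nabla\Phi(x) \cdot v_i = 0$ hold on some irreducible projective curve $\mathcal C \subseteq V$ through $x^*$.

We view $\psi(x) := \tau(x) \wedge v_1 \wedge \dots \wedge v_c$ as a linear form on $\C^{r+2}$. It is non-zero at $x^*$. If $x \in \mathcal C \cap U$ and $\psi(x) \neq 0$, then $\ker \psi(x)$ is spanned by $P_x$ and the $v_i$, so it equals $\ker \nabla\Phi(x)$. Thus $\psi$ and $\nabla\Phi$ are proportional along $\mathcal C$. As $X$ is smooth, $\nabla\Phi$ vanishes nowhere on $\mathcal C$. Therefore $\psi = g \nabla\Phi$, where $g$ is a non-zero global section of $\mathcal O_{\mathcal C}(e+\ell-d)$. This forces $e \geq d - \ell$, whereas $V$ is small.
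\end{proof}

\subsection{Proof of Theorem \ref{gentype}}
From now on we put
\begin{equation}
\label{theta}
\vartheta := \frac{r+1}{r\, d^{1/r}}.
\end{equation}

\begin{lemma}
\label{specialsmall}
Let $d \geq r+3$ and $\kappa = 1$. Every variety $V \subseteq X$ of dimension $m \geq 1$ with $\theta(V) > \vartheta$ is small.
\end{lemma}

\begin{proof}
The hypothesis on $V$ and the weighted inequality of arithmetic and geometric means give
$$
\deg V < \Bigl(1 + \frac{r-m}{m(r+1)}\Bigr)^m d^{m/r} \leq 3^{1-m/r} d^{m/r} \leq d - (d-3)\frac{r-m}{r} \leq d - (r-m).
$$
Finally $r - m \geq \ell_m$.
\end{proof}

Apply Proposition \ref{key} to $X$, with $\kappa = 1$ and all $\theta_m$ equal to $\vartheta$. By Lemma \ref{specialsmall}, the points of $X(B)$ outside $\bigcup_{m \geq 1} \Sigma_m$ lie in $E_0$. Hence
\begin{equation}
\label{generic}
\Bigl|X(B) \setminus \bigcup_{m \geq 1} \Sigma_m\Bigr| \ll B^{r\vartheta+\eps}.
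\end{equation}
By Proposition \ref{sweep}, this union is a proper closed subset of $X$ of degree $O_{r,d}(1)$. \qed

\section{Proof of Theorem \ref{hyper}}
\subsection{Preparation of the strata}
We keep the notation of the previous section, with $r = 2n-2$. Implied constants may depend on $n$, $d$ and $\eps$, but not on $X$. Condition \eqref{range} gives
\begin{equation}
\label{numerics}
d > 4^{n-1}\exp(-1), \qquad d \geq r+3, \qquad \vartheta < \frac{n}{2n-2}.
\end{equation}

By Proposition \ref{sweep}, the set $\Sigma_m$ is empty for $m \geq n$, and $\Sigma_{n-1}$ has dimension at most $n-1$ and degree $O(1)$. The linear spaces of dimension $n-1$ in $X$ are small, so they are components of $\Sigma_{n-1}$. Hence there are $O(1)$ of them, and they carry $O(B^n)$ rational points of height at most $B$.

Put $\Sigma_0 := X$. For $0 \leq m \leq n-1$, let $X_m$ be the set of points of $\Sigma_m$ which lie in no $\Sigma_{m'}$ with $m' > m$, and in none of these linear spaces. A set is {\it negligible} if it has $O(B^{n-\delta})$ rational points of height at most $B$, for some $\delta = \delta(n,d) > 0$. We must show that every $X_m$ is negligible. For $X_0$ this follows from \eqref{generic} and \eqref{numerics}.

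We need two standard consequences of Minkowski's second theorem. A lattice $\Lambda$ of rank $k$ has a basis $b_1, \dots, b_k$ with $\prod |b_i| \ll \covol \Lambda$. And if $\Lambda$ contains $k$ independent vectors of length at most $R$, then
\begin{equation}
\label{lattice}
|\{v \in \Lambda : |v| \leq R\}| \ll R^k/\covol \Lambda.
\end{equation}
For a vector subspace $L \subseteq \C^{2n}$ defined over $\Q$, we put $H(L) := \covol(L \cap \Z^{2n})$.

We call $\alpha \geq n$ {\it admissible} if every smooth hypersurface of degree $d$ in $\PP^{2n-1}$ has $O_\alpha(T^\alpha)$ rational points of height at most $T$, for all $T \geq 1$. By the trivial bound, $2n-1$ is admissible.

\begin{lemma}
\label{low}
Let $\alpha$ be admissible and let $0 \leq \sigma \leq 1$. Consider the subspaces $L$ of dimension $k$, defined over $\Q$, on which $\Phi$ vanishes and for which $H(L) \leq B^\sigma$. Together they contain $O_\alpha(B^{k + (\alpha-1)\sigma + \eps})$ integral vectors of $[-B,B]^{2n}$.
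\end{lemma}

\begin{proof}
The vectors of a basis of $L \cap \Z^{2n}$ as above are primitive, and they represent points of $X$. Placing their lengths in dyadic intervals, we see that $O_\alpha(T^{\alpha+\eps})$ of these subspaces have $H(L) \leq T$. As $|b_i| \ll B$, each $L$ contributes $O(B^k/H(L))$ vectors by \eqref{lattice}. We conclude by summing over dyadic values of $H(L)$.
\end{proof}

\subsection{The set $X_m$ is negligible for $2 \leq m \leq n-1$}
\label{highm}
Put
$$
u := n-1-m, \qquad \varphi := d^{-1/(2n-3)}, \qquad R := B^{1-\varphi},
$$
so that $0 \leq u \leq n-3$. The affine cone over $\Sigma_m$ has dimension at most $r-m+1 = n+u$. We apply Proposition \ref{key} to its projective closure, with $\kappa = 0$ and with all the $n+u$ exponents equal to $\varphi$. The integral vectors of the cone in $[-B,B]^{2n}$ are covered by
\begin{equation}
\label{pieces}
O\bigl(B^{(n+u)\varphi+\eps}\bigr)
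\end{equation}
pieces. Each piece is a single point or a set $V \cap \fa$, where $\fa$ is a class modulo some $q \geq B^\varphi$, and where $V$ is an affine subvariety of the cone with
$$
k := \dim V \leq 2n-3, \qquad \deg V < d^{k/(2n-3)} \leq d.
$$
We only keep the pieces containing a vector $x$ which represents a point of $X_m$.

Let $\overline V \subseteq \Sigma_m$ be the closure of the image of $V \setminus \{0\}$ in $\PP^{2n-1}$. Its degree is at most $\deg V$. Its dimension $k'$ is $k-1$ if $V$ is a cone with vertex $0$, and $k$ otherwise. We claim that $k' \leq m$. For $m = n-1$ this is clear, since $\dim \Sigma_{n-1} \leq n-1$. So let $m \leq n-2$, which implies $n \geq 4$, and suppose that $k' > m$. Then $\overline V$ is not small, because it meets $X_m$. As $\deg \overline V < d$, this gives $\ell_{k'} > 0$, so $k' \leq n-1$ and $k \leq n$. But $d \geq 29$ and $d \geq 5n$ when $n \geq 4$. Hence
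$$
\deg \overline V < d^{n/(2n-3)} \leq d^{4/5} < 3d/5 \leq d - 2n < d - \ell_{k'},
$$
and $\overline V$ is small after all. This proves the claim.

So either $k \leq m$, or $V$ is a cone of dimension $m+1$. The map $z \mapsto (z-x)/q$ sends $V \cap \fa$ bijectively onto a set $S$ of integral points of $[-2R,2R]^{2n}$ lying on the variety $(V-x)/q$. We call the piece {\it linear} if $V$ is a vector space of dimension $m+1$ which is spanned by $S$.

\subsubsection{If the piece is not linear}
Such a piece has $O(R^{m+1/2+\eps})$ elements. This follows from the trivial bound, unless $V$ has dimension $m+1$ and degree at least $2$. In that case we use Pila's theorem \cite[Theorem A]{Pila}: an affine variety in $\C^N$ of dimension $k$ and degree $e$ has $O_{N,e,\eps}(R^{k-1+1/e+\eps})$ integral points in $[-R,R]^N$. (For a variety not defined over $\Q$, intersect it with a conjugate and use the trivial bound.)

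By \eqref{pieces}, these pieces contribute $O(B^{\beta+2\eps})$ points, with
$$
\beta = (n+u)\varphi + \Bigl(n-u-\frac12\Bigr)(1-\varphi) = n + u(2\varphi-1) - \frac{1-\varphi}{2}.
$$
This is an affine function of $u$, and it is less than $n$ at $u=0$. To see that $\beta < n$, it remains to consider $u = n-3$ with $n \geq 4$. The required inequality is then $1/\varphi > 2 - 1/(2n-5)$. It holds by \eqref{numerics}, since
$$
\Bigl(2 - \frac{1}{2n-5}\Bigr)^{2n-3} < 2^{2n-3}\exp(-1/2) < 4^{n-1}\exp(-1) < d.
$$

\subsubsection{If the piece is linear}
Here $u \geq 1$, because $X_{n-1}$ avoids the linear spaces of dimension $n-1$ in $X$. The space $V$ is defined over $\Q$, and $|S| \ll R^{m+1}/H(V)$ by \eqref{lattice}. Put $\sigma := 2u\varphi/(2n-1)$, which is less than $1$. The pieces with $H(V) > B^\sigma$ contribute $O(B^{\beta'+\eps})$ points, where
$$
\beta' = (n+u)\varphi + (n-u)(1-\varphi) - \sigma = n - u + (2n-2)\sigma.
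$$
Lemma \ref{low}, with $k = n-u$ and $\alpha = 2n-1$, gives the same bound for the union of the other pieces. Finally $\beta' < n$, because \eqref{range} implies
$$
\varphi < d^{-1/(2n-2)} < \frac{n}{2n-1} < \frac{2n-1}{4n-4}.
$$
So $X_m$ is negligible.

\subsection{The set $X_1$ is negligible}
The set $\Sigma_1$ has dimension at most $2n-3$. We apply Proposition \ref{key} to it, with $\kappa = 1$ and
$$
\theta_1 = 1, \qquad \theta_2 = \dots = \theta_{2n-3} = \vartheta.
$$
The special varieties of dimension at least $2$ are small by Lemma \ref{specialsmall}, so they do not meet $X_1$. The special curves are the lines. Now put $\sigma := (2n-4)\vartheta/n$. By \eqref{numerics} we have $\sigma < (n-2)/(n-1)$, so
$$
c := n - 2 - (n-1)\sigma > 0.
$$
The points of $X_1$ of height at most $B$ are covered by $O(B^{1+n\sigma+\eps})$ pieces. Each is a single point or a set $V \cap \fa$, where $V$ is a line and $\fa$ is a class modulo some squarefree $q \geq B$.

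Suppose that $V \cap \fa$ has at least two points, one of which is represented by the primitive vector $x$. Then the plane $L \subset \C^{2n}$ over $V$ is defined over $\Q$. By the Chinese remainder theorem, the primitive vectors representing $V \cap \fa$ lie in the lattice $\Z x + q(L \cap \Z^{2n})$, which has covolume $qH(L)$. So \eqref{lattice} gives
$$
|V \cap \fa| \ll \frac{B^2}{qH(L)} \leq \frac{B}{H(L)}.
$$
Hence the pieces with one point, and those with $H(L) > B^\sigma$, contribute $O(B^{2+(n-1)\sigma+\eps})$ points. We treat the remaining ones by Lemma \ref{low}. For every admissible $\alpha$, we conclude that the number of rational points of $X_1$ of height at most $B$ is
\begin{equation}
\label{X1}
\ll_\alpha B^{2+(\alpha-1)\sigma+\eps} \leq B^{\alpha - c + \eps}.
\end{equation}

We already know that $X \setminus X_1$ has $O(B^n)$ rational points of height at most $B$. So \eqref{X1} shows that $\max(n, \alpha - c/2)$ is admissible whenever $\alpha$ is. Starting from $\alpha = 2n-1$, we find after finitely many steps that $n$ is admissible. Then \eqref{X1} with $\alpha = n$ shows that $X_1$ is negligible. Theorem \ref{hyper} follows. \qed

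\section{Proof of Theorem \ref{central} and of the corollaries}
\subsection{From value sets to coverings}
The deductions in this section follow the pattern of the binary case in \cite{FK1} and \cite{SX}. We assume \eqref{range} throughout.

\begin{lemma}
\label{graphs}
Let $F, G \in {\rm Form}(n,d)$ be definite. The set $I := \{\gamma \in {\rm GL}(n,\Q) : G \circ \gamma = F\}$ is finite. All but $O(B^{n-\delta})$ of the integral solutions $(x,y) \in [-B,B]^{2n}$ of $F(x) = G(y)$ satisfy $y = \gamma x$ for some $\gamma \in I$.
\end{lemma}

\begin{proof}
The hypersurface $F(x) = G(y)$ is smooth. By Theorem \ref{hyper}, its cone contains $O(1)$ vector spaces $L$ of dimension $n$. The graphs of the elements of $I$ are among them, so $I$ is finite. Sorting the solutions outside these spaces by the greatest common divisor $k$ of their coordinates, we see that their number is $\ll 1 + \sum_{k \leq B} (B/k)^{n-\delta} \ll B^{n-\delta}$.

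If $L \cap \Q^{2n}$ has dimension less than $n$, then $L$ contains $O(B^{n-1})$ solutions. Suppose that it has dimension $n$. Since $F$ and $G$ are definite, both projections $L \cap \Q^{2n} \to \Q^n$ are injective. So $L$ is the graph of an element of $I$.
\end{proof}

Taking $G = F$, we see that $\Gamma$ is finite. In particular its elements have determinant $\pm 1$.

\vskip .3cm \noindent $\bullet$ {\it Proof of item 1.}
If $G = F \circ \rho$ and \eqref{covering} holds, we apply $F$ to both sides and obtain $G(\Z^n) = F(\Z^n)$.

Conversely, suppose that $G(\Z^n) = F(\Z^n)$. By homogeneity and continuity, $G$ does not change sign on $\R^n$. Any real zero of $G$ is therefore a zero of its gradient, so $G$ is definite. For each $x \in \Z^n$ there is $y \in \Z^n$ with $G(y) = F(x)$, and definiteness gives $|y| \ll_{F,G} |x|$. By Lemma \ref{graphs}, the set
$$
\Z^n \setminus \bigcup_{\gamma \in I} \gamma^{-1}\Z^n
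$$
has density zero. It is a union of residue classes modulo some integer, so it is empty. In particular $I \neq \emptyset$, and $G = F \circ \rho$ for some $\rho \in {\rm GL}(n,\Q)$. The inverses of the elements of $I$ form the coset $\Gamma\rho$. Hence $\Z^n \subseteq \Gamma\rho\Z^n$. Exchanging $F$ and $G$ gives $\Z^n \subseteq \rho^{-1}\Gamma\Z^n$. These two inclusions prove \eqref{covering}.

\vskip .3cm \noindent $\bullet$ {\it Proof of item 2.}
By Minkowski's theorem on finite subgroups of ${\rm GL}(n,\Q)$, the order $g$ of $\Gamma$ is bounded in terms of $n$. The ${\rm GL}(n,\Z)$--class of $G = F \circ \rho$ is determined by the lattice $M := \rho\Z^n$, and we may replace $\rho$ by any element of $\Gamma\rho$.

By \eqref{covering}, the $g$ lattices $\Z^n \cap \gamma M$ cover $\Z^n$. One of them has index at most $g$, and we may assume that it is $\Z^n \cap M$. Comparing densities in $M \subseteq \Gamma\Z^n$, we get $\covol M \geq 1/g$. Hence $[M : \Z^n \cap M] \leq g^2$. With $k := (g^2)!$ we obtain $k\Z^n \subseteq M \subseteq k^{-1}\Z^n$, which leaves $O_n(1)$ possibilities for $M$.

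Now let $g \leq 4$. Since $-{\rm id} \in \Gamma$, each side of \eqref{covering} involves at most two distinct lattices. No group is the union of two proper subgroups. So $\Z^n \subseteq \gamma M$ and $M \subseteq \gamma'\Z^n$ for some $\gamma, \gamma' \in \Gamma$. Comparing covolumes, we find that $\gamma M = \Z^n$. Thus $G = F \circ (\gamma\rho)$ with $\gamma\rho \in {\rm GL}(n,\Z)$.

\vskip .3cm \noindent $\bullet$ {\it Proof of item 3.}
Put $\Omega := \Gamma\Z^n$, so that $F(\Omega) = F(\Z^n)$. Let $k$ be a common denominator for the entries of the elements of $\Gamma$. The set $\Omega$ is contained in $k^{-1}\Z^n$ and is invariant under translation by $k\Z^n$. By inclusion and exclusion its density is $|\Gamma| w_F$, and this is at least $1$. With $B := T^{1/d}$, the number of $x \in \Omega$ with $|F(x)| \leq T$ is therefore
$$
|\Gamma|\, w_F A_F B^n + O_F(B^{n-1}).
$$
Call such an $x$ good if its stabilizer in $\Gamma$ is trivial and $\{y \in \Omega : F(y) = F(x)\} = \Gamma x$. The first condition fails for $O_F(B^{n-1})$ points. The second fails for $O_F(B^{n-\delta})$ points, by Lemma \ref{graphs} applied to the pairs $(kx,ky)$ with $G = F$. Each value taken at a good point is taken at exactly $|\Gamma|$ points of $\Omega$, all of them good. Dividing by $|\Gamma|$, we obtain the asymptotic formula. This ends the proof of Theorem \ref{central}. \qed

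\subsection{Sums of like powers}
\begin{lemma}
\label{hessian}
Let $d \geq 3$ and let $\lambda_1, \dots, \lambda_n$ be linear forms in $u_1, \dots, u_n$. Suppose that $\sum a_i u_i^d = \sum b_i \lambda_i^d$, with non-zero constants $a_i$ and $b_i$. Then, after reordering, $a_i u_i^d = b_i \lambda_i^d$ for all $i$.
\end{lemma}

\begin{proof}
The Hessian determinant of the left-hand side is a non-zero multiple of $\prod u_i^{d-2}$. That of the right-hand side is a multiple of $\prod \lambda_i^{d-2}$. So, after reordering, $\lambda_i$ is proportional to $u_i$. It remains to compare coefficients.
\end{proof}

\begin{proof}[Proof of Corollary \ref{paucity}]
As in the proof of Lemma \ref{graphs}, Theorem \ref{hyper} shows that all but $O(B^{n-\delta})$ solutions lie in a vector space $L$ of dimension $n$ on which the equation holds identically. Some $n$ of the $2n$ variables are coordinates on $L$. By Lemma \ref{hessian}, the $2n$ terms of the equation cancel in pairs on $L$. At a point of $L$ with positive coordinates, each pair must consist of an $x_i$ and a $y_j$ with $x_i = y_j$. So $y$ is a permutation of $x$. There are $n!\,B^n + O(B^{n-1})$ such solutions.
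\end{proof}

\begin{proof}[Proof of Corollary \ref{three}]
Let $F = x^d + y^d + z^d$. By Lemma \ref{hessian}, the group $\Gamma$ consists of the signed permutation matrices. Hence \eqref{covering} says that $M := \rho\Z^3$ is contained in $\Z^3$ and meets every orbit of $\Gamma$ in $\Z^3$.

Let $M$ have this property. Using the orbits of $(1,0,0)$ and $(1,1,1)$, and replacing $M$ by some $\gamma M$, we may assume that $M$ contains both these vectors. Then
$$
M = \{(x,y,z) \in \Z^3 : y \equiv z \bmod k\}
$$
for some $k \geq 1$. This lattice meets the orbit of $(0,1,2)$ only if $k \leq 3$. Conversely, for $k \leq 3$ there are at most two residues modulo $k$ up to sign. Among any three integers, two are then congruent up to sign, so $M$ meets every orbit.

These three lattices give the forms of the statement. The corresponding volumes $A_G$ are $A_F/k$, so the three forms are inequivalent.
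\end{proof}

\begin{thebibliography}{99}

\bibitem{BoP}
E.~Bombieri and J.~Pila,
\emph{The number of integral points on arcs and ovals.}
Duke Math. J. {\bf 59} (1989), 337--357.

\bibitem{BHB3}
T.~D.~Browning and D.~R.~Heath-Brown,
\emph{Equal sums of three powers.}
Invent. Math. {\bf 157} (2004), 553--573.

\bibitem{BHB}
T.~D.~Browning and D.~R.~Heath-Brown,
\emph{The density of rational points on non-singular hypersurfaces, II.} With an appendix by J.~M.~Starr.
Proc. London Math. Soc. (3) {\bf 93} (2006), 273--303.

\bibitem{FK1}
\'E.~Fouvry and P.~Koymans,
\emph{Binary forms with the same value set I.}
Preprint, arXiv:2404.11231.

\bibitem{FK2}
\'E.~Fouvry and P.~Koymans,
\emph{Binary forms with the same value set II. The case of ${\bf D}_4$.}
Preprint, 2024.

\bibitem{FK3}
\'E.~Fouvry and P.~Koymans,
\emph{Binary forms with the same value set III. The case of ${\bf D}_3$ and ${\bf D}_6$.}
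Preprint, 2024.

\bibitem{HB}
D.~R.~Heath-Brown,
\emph{The density of rational points on curves and surfaces.} With an appendix by J.-L.~Colliot-Th\'el\`ene.
Ann. of Math. (2) {\bf 155} (2002), 553--598.

\bibitem{Laz}
R.~Lazarsfeld,
\emph{Positivity in algebraic geometry II.}
Springer, Berlin, 2004.

\bibitem{LRT}
C.~Lutsko, N.~Rome and N.~Technau,
\emph{Poissonian correlations of $\alpha n^d$ mod $1$.}
Preprint, arXiv:2605.06974.

\bibitem{Mum}
D.~Mumford,
\emph{Varieties defined by quadratic equations.}
In: Questions on algebraic varieties (C.I.M.E., Varenna, 1969), Cremonese, Rome, 1970, 29--100.

\bibitem{Pila}
J.~Pila,
\emph{Density of integral and rational points on varieties.}
Ast\'erisque {\bf 228} (1995), 183--187.

\bibitem{Sa05}
P.~Salberger,
\emph{Counting rational points on hypersurfaces of low dimension.}
Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 38} (2005), 93--115.

\bibitem{Sa07}
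P.~Salberger,
\emph{On the density of rational and integral points on algebraic varieties.}
J. Reine Angew. Math. {\bf 606} (2007), 123--147.

\bibitem{Sa23}
P.~Salberger,
\emph{Counting rational points on projective varieties.}
Proc. London Math. Soc. (3) {\bf 126} (2023), 1092--1133.

\bibitem{SW}
P.~Salberger and T.~D.~Wooley,
\emph{Rational points on complete intersections of higher degree, and mean values of Weyl sums.}
J. London Math. Soc. (2) {\bf 82} (2010), 317--342.

\bibitem{SX}
C.~L.~Stewart and S.~Y.~Xiao,
\emph{On the representation of integers by binary forms.}
Math. Ann. {\bf 375} (2019), 133--163.

\bibitem{Ver}
M.~Verzobio,
\emph{Counting rational points on smooth hypersurfaces with high degree.}
Preprint, arXiv:2503.19451.

\end{thebibliography}
\end{document}
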